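\documentclass[a4paper,10pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=22mm]{geometry}

\newcommand{\Om}{\Omega}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hei}{{\mathbb H}_{1}}
\newcommand{\bd}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Ch}{\mathcal{C}}
\newcommand{\PP}{\mathcal{P}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{observ}{Observation}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{ex}{Example}

\begin{document}

\title{Boundary correspondence in the Heisenberg group $\Hei$ and the extension of quasiconformal mappings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the boundary values of quasiconformal mappings of balls and half-spaces in the Heisenberg group $\Hei$. More generally, we treat smooth bounded domains with elliptic characteristic points, a class which contains all smooth bounded convex domains. For topological balls in this class we prove the Beurling--Ahlfors theorem. Although $\Hei$ has no quasiconformal reflections, we also show that quasiconformal mappings between such domains extend across the boundary, and to the whole group in the case of balls.
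\end{abstract}

\section{Introduction}

The study of boundary values of quasiconformal mappings begins with a theorem of Beurling and Ahlfors~\cite{ba}: \emph{an increasing homeomorphism of the line is induced by a quasiconformal self-map of the half-plane if and only if it is quasisymmetric}. Ahlfors~\cite{ah}, Carleson~\cite{ca} and finally Tukia--V\"ais\"al\"a~\cite{tv} carried this result to half-spaces and balls of every dimension. A second basic fact of the Euclidean theory is that a quasiconformal mapping between smooth domains can be continued across the boundary by reflection. See Gehring~\cite{ge} for global extension theorems.

In this work we ask for both results in the Heisenberg group $\Hei$, whose quasiconformal theory is due to Kor\'anyi--Reimann~\cite{kr1,kr2} and Pansu~\cite{pa}. One implication is known. By the theory of uniform domains and Loewner spaces, see Capogna--Tang~\cite{ct} and Heinonen--Koskela~\cite{hk}, quasiconformal mappings between smooth domains have quasisymmetric boundary values. Two questions remain. Which boundary maps occur? Can a quasiconformal mapping be continued across the boundary? We are not aware of an earlier answer to either of them, even for the ball.

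The Euclidean arguments do not apply. Quasiconformal mappings of $\Hei$ satisfy the contact equation, which is destroyed by averaging and by piecewise linear gluing. Moreover, they all preserve orientation, so there is no quasiconformal reflection in any surface. For \emph{smooth} boundary maps which preserve the characteristic foliation together with its singularities, the extension problem belongs to contact topology, see Giroux~\cite{gi} and Eliashberg~\cite{el}. Quasiconformal mappings between some particular domains were recently constructed by Platis~\cite{pl}. A general quasisymmetric boundary map, however, may be nowhere differentiable in the Euclidean sense, see Example~\ref{ex-rough}.

In Section~\ref{sec-ell} we introduce elliptic domains, Definition~\ref{def-ell}. They include all smooth bounded convex domains, in particular the balls of the Heisenberg metric. We identify a collar of the boundary with a set of lines tangent to the boundary, and we describe quasisymmetric boundary maps in local coordinates. For the vertical plane this description is known, see Tyson~\cite{ty}, Dymarz--Peng~\cite{dp} and Shanmugalingam--Xie~\cite{sx}. We include a proof of the local version that we need.

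Section~\ref{sec-approx} contains the main construction. As in \cite{ba}, we smooth the boundary map at every scale $\eps$. The smoothed map acts on tangent lines, and this action satisfies the contact equation automatically. It has bounded distortion in a collar of width comparable to $\eps$. We then pass from one scale to the next by the flow of a truncated contact Hamiltonian. Gluing approximations scale by scale is the scheme of \cite{ca,tv}, while the use of contact flows to produce quasiconformal mappings goes back to \cite{kr1,kr2}.

Our results are proved in Section~\ref{sec-ext}. We show that \emph{a homeomorphism between the boundaries of two elliptic domains bounded by spheres is induced by a quasiconformal mapping if and only if it is quasisymmetric and sense-preserving} (Theorem~\ref{thm-ba}). Next, we prove that \emph{every quasiconformal mapping between elliptic domains extends quasiconformally across the boundary}, and to all of $\Hei$ if the boundary is a sphere (Theorem~\ref{thm-refl}). Theorem~\ref{thm-half} gives the corresponding statements for the vertical half-space. For arbitrary smooth domains we obtain an extension across an open dense part of the boundary (Corollary~\ref{cor-local}). We do not treat extension at hyperbolic or degenerate characteristic points, nor the higher Heisenberg groups. The facts from contact geometry that we use are collected in the Appendix.

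\section{Preliminaries}

In this section we fix notation and state the known results on quasiconformal mappings needed later. Smooth means $C^\infty$. We write $a\approx b$ if $a/b$ lies between two positive constants.

\subsection{The Heisenberg group $\Hei$}

We use coordinates $(z,t)\in\mathbb C\times\R$, $z=x+iy$, the product $(z,t)(z',t')=(z+z',\,t+t'+2\,{\rm Im}\,z\bar z')$ and the contact form
\[
 \omega=dt+2(x\,dy-y\,dx).
\]
Vectors in $\ker\omega$ are called horizontal, and they are measured by $g=dx^2+dy^2$. The Heisenberg distance is $d(p,q)=\|p^{-1}q\|$, where $\|(z,t)\|=(|z|^4+t^2)^{1/4}$. It is comparable to the length distance defined by $g$ on horizontal curves. The dilations are the maps $(z,t)\mapsto(\lambda z,\lambda^2t)$.

A \emph{contactomorphism} is a smooth diffeomorphism which preserves $\ker\omega$. It multiplies $\omega\wedge d\omega$ by a square, and so it is sense-preserving. The Cayley transform identifies $\Hei\cup\{\infty\}$ with the standard contact sphere $S^3$, and it is conformal on horizontal vectors, see \cite{kr1}.

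\subsection{Quasiconformal and quasisymmetric mappings}

\begin{defn}
A homeomorphism $f$ between open subsets of $\Hei$ is \emph{quasiconformal} if the function
\[
 H_f(p)=\limsup_{r\to0}\frac{\max\{d(f(p),f(q)):d(p,q)=r\}}{\min\{d(f(p),f(q)):d(p,q)=r\}}
\]
is bounded. An embedding $h$ between metric spaces is \emph{$\eta$-quasisymmetric}, where $\eta$ is a homeomorphism of $[0,\infty)$, if $d(p,q)\le\lambda\, d(p,q')$ implies $d(h(p),h(q))\le\eta(\lambda)\,d(h(p),h(q'))$.
\end{defn}

A quasiconformal mapping is locally $\eta$-quasisymmetric with $\eta$ depending only on $\sup H_f$, see \cite{kr2,hk}. It is also sense-preserving. Indeed, by \cite{pa} its blow-ups at almost every point converge locally uniformly to a graded automorphism of $\Hei$, and such automorphisms are contactomorphisms.

\begin{observ}\label{obs-glue}
Let $\Sigma$ be a smooth surface, closed in an open set $U\subset\Hei$. Let $f:U\to\Hei$ be an embedding, quasiconformal in $U\setminus\Sigma$. Suppose that, for a fixed $\eta$, near each point of $\Sigma$ the map $f$ is $\eta$-quasisymmetric on each of the two closed sides of $\Sigma$. Then $f$ is quasiconformal.
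\end{observ}

\begin{proof}
Let $p\in\Sigma$ and let $r$ be small. Choose $q_0\in\Sigma$ with $d(p,q_0)=r$. Any $q$ with $d(p,q)=r$ lies on one closed side together with $p$ and $q_0$. Hence $d(f(p),f(q))$ and $d(f(p),f(q_0))$ differ by a factor at most $\eta(1)$, and $H_f(p)\le\eta(1)^2$.
\end{proof}

\subsection{The Loewner condition and uniform domains}

A domain $\Om$ is \emph{uniform} if any two of its points $p,q$ can be joined by a curve of length at most $C\,d(p,q)$, such that the distance from each point of the curve to $\bd\Om$ is at least $1/C$ times the length of the shorter of the two subarcs ending there. Smooth bounded domains in $\Hei$ are uniform, by Monti--Morbidelli~\cite{mm}. So is the half-space $\Hei^+=\{y>0\}$: dilations and translations preserving $\Hei^+$ move any two of its points into a fixed smooth bounded subdomain which agrees with $\Hei^+$ near the origin.

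Uniform domains in $\Hei$ are Ahlfors $4$-regular Loewner spaces, see Bonk--Heinonen--Koskela~\cite[Chapter 6]{bhk}. Hence the results of \cite[Sections 3 and 4]{hk} give the following.

\begin{thm}\label{thm-qs}
Let $f$ be a quasiconformal mapping between two bounded uniform domains in $\Hei$, or a quasiconformal self-map of $\Hei^+$ which takes bounded sets to bounded sets. Then $f$ extends to a quasisymmetric homeomorphism between the closures.
\end{thm}

\section{Elliptic domains in the Heisenberg group $\Hei$}\label{sec-ell}

In this section we define our class of domains and set up coordinates near the boundary, with bounds that remain uniform as one approaches a characteristic point. We then express quasisymmetric boundary maps in these coordinates.

\subsection{Characteristic points}

Let $\Om$ be a smooth bounded domain and $\Sigma=\bd\Om$. A point $p\in\Sigma$ is \emph{characteristic} if $T_p\Sigma=\ker\omega_p$. We denote the set of such points by $\Ch$ and put $S=\Sigma\setminus\Ch$. On $S$ we have the line field $\ell=TS\cap\ker\omega$, whose integral curves we call \emph{leaves}.

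Translate $p\in\Ch$ to the origin. Then $\Sigma$ is locally a graph $t=\varphi(z)$ with $\varphi(0)=0$ and $\nabla\varphi(0)=0$. The leaves are the trajectories of the field
\[
 \xi=(2x+\varphi_y)\,\bd_x+(2y-\varphi_x)\,\bd_y,
\]
which is defined by $\iota_\xi(dx\wedge dy)=\omega|_\Sigma$. The matrix $D\xi(0)$ has trace $4$ and determinant $4+\det D^2\varphi(0)$.

\begin{defn}\label{def-ell}
The point $p$ is \emph{elliptic} if $\det D^2\varphi(0)>-4$. A smooth bounded domain is \emph{elliptic} if all its characteristic points are elliptic.
\end{defn}

\begin{ex}
Every smooth bounded convex domain is elliptic, because left translations are affine and so $\det D^2\varphi(0)\ge0$. In particular, this applies to the ball $\{|z|^4+t^2<1\}$.
\end{ex}

\subsection{Collars}\label{sec-collar}

For a surface $S$ let $\PP S$ be the manifold of lines tangent to $S$. Given coordinates $(u,v)$ on $S$, we assign to the line $dv=m\,du$ the coordinates $(u,v,m)$. The equation $dv-m\,du=0$ defines a contact structure on $\PP S$ which does not depend on the coordinates. The differential of a diffeomorphism $k:S\to S'$ induces a contactomorphism $\PP S\to\PP S'$, the classical \emph{prolongation} of $k$.

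The group $\Hei$ is itself a space of lines. If
\begin{equation}\label{eq-flat}
 u=x,\qquad v=t+2xy,\qquad m=4y,
\end{equation}
then $\omega=dv-m\,du$. On the \emph{vertical plane} $W=\{y=0\}$ the distance $d$ is comparable to the parabolic distance
\[
 \rho\big((u,v),(u',v')\big)=|u-u'|+|v-v'|^{1/2}.
\]
A second model is suited to characteristic points. For $z=|z|e^{i\theta}\ne0$ put
\begin{equation}\label{eq-cyl}
 s=\log|z|,\qquad \tau=2\theta+\frac{t}{|z|^2},\qquad \mu=-\frac{2t}{|z|^2}.
\end{equation}
Then $|z|^{-2}\omega=d\tau-\mu\,ds$. Thus $\{z\neq0\}$ is identified with the set of lines of finite slope tangent to the cylinder $Z=\R\times(\R/4\pi\mathbb Z)$. Dilations and rotations act as translations of $Z$.

Now let $\Om$ be elliptic, so that $\Ch$ is finite, and let $p\in\Ch$. The eigenvalues of $D\xi(0)$ have positive real parts. After an automorphism $(z,t)\mapsto(Mz,t)$ with $M\in SL_2(\R)$ we may therefore assume that $\langle\xi,z\rangle\ge c|z|^2$ near $0$. We call the resulting coordinates \emph{normal} at $p$. On $\Sigma$ we have $\bd\tau/\bd\theta=\langle\xi,z\rangle/|z|^2\ge c$, and $\varphi/|z|^2$ is bounded together with all its derivatives in $(s,\theta)$. Hence near $p$ the surface $S$ is a graph
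\[
 \mu=\psi(s,\tau),\qquad s<s_0,
\]
where $\psi$ and all its derivatives are bounded. We call this part of $S$ the \emph{end} at $p$. It has coordinates $(s,\tau)$, and its leaves are the solutions of $d\tau/ds=\psi$.

By a partition of unity, choose near $S$ a horizontal vector field $\nu$ transverse to $S$ and equal to $\pm\bd_\mu$ along each end. Let $\pi$ be the projection to $S$ along $\nu$, and send a point $q$ to the line $d\pi(\ker\omega_q)\in\PP S$. In coordinates $(u,v,w)$ with $\nu=\bd_w$ we have $\omega=a\,du+b\,dv$, and the condition $\omega\wedge d\omega\ne0$ says that this line turns with nonzero speed as $w$ varies. So we obtain a contactomorphism from a neighborhood of $S$ in $\Hei$ onto a neighborhood of the section $\ell$ in $\PP S$. It takes $S$ to $\ell$, and along the ends it is given by \eqref{eq-cyl}.

Give $S$ a complete Riemannian metric equal to $ds^2+d\tau^2$ on the ends. Let $\vartheta$ be the signed angle from $\ell$ to a nearby line, and put
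\[
 N(r)=\{|\vartheta|<r\}\subset\PP S.
\]
For small $r$ we regard $N(r)$ as an open subset of $\Hei\setminus\Ch$ containing $S$. We also fix a positive smooth function $\delta$ on $\Hei\setminus\Ch$, equal to $\|\cdot\|$ in normal coordinates near each $p\in\Ch$ and constant outside a compact set.

An \emph{adapted chart} is a chart $(u,v)$ of $S$ in which the leaves are the lines $v={\rm const}$. We use finitely many of them on the compact part of $S$. On the ends we use the charts in which $u=s-s_1$ and $v$ is, up to a constant, the value of $\tau$ at the point $s=s_1$ of the leaf. We allow changes of the signs of $u$ and $v$, and we work only in small boxes which stay away from the edges of the charts. The changes of coordinates have locally the form $(U(u,v),V(v))$, with uniformly bounded derivatives of every order. For small $m$, and uniformly over the charts,
\begin{equation}\label{eq-geom}
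 \vartheta=m\,\vartheta_1,\qquad \frac{g}{\delta^2}\approx du^2+dm^2\ \text{ on horizontal vectors},\qquad d\approx\delta\rho\ \text{ on }S,
\end{equation}
where $|\vartheta_1|\approx1$ and $\vartheta_1$ has bounded derivatives. These bounds follow from compactness away from $\Ch$, and from the bounds on $\psi$ and dilation invariance on the ends. The last relation follows from the second one by comparison with \eqref{eq-flat}.

Objects attached to a second elliptic domain $\Om'$ will carry a prime.

\begin{defn}
A contactomorphism $\Phi$ between open subsets of $\Hei\setminus\Ch$ and $\Hei\setminus\Ch'$ has \emph{stretch at most $B$} if $d\Phi$ changes the length of each horizontal vector by a factor between $1/B$ and $B$. Here lengths are measured by $g/\delta^2$ in the source and by $g/\delta'^2$ in the target.
\end{defn}

\subsection{Quasisymmetric maps of the boundary}

The next lemma is a length-area argument, cf.\ \cite{ty,dp,sx}.

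\begin{lem}\label{lem-rigid}
Let $h:[-1,1]^2\to\R^2$ be $\eta$-quasisymmetric with respect to $\rho$, and let $\lambda$ be the $\rho$-diameter of its image. Then $h(u,v)=(F(u,v),G(v))$. On $[-\frac12,\frac12]^2$ we have
\[
 |F(u,v)-F(u',v)|\approx\lambda|u-u'|,\qquad |G(v)-G(v')|\approx\lambda^2|v-v'|,\qquad |F(u,v)-F(u,v')|\le C\lambda|v-v'|^{1/2},
\]
with constants depending only on $\eta$.
\end{lem}

\begin{proof}
Tile the square by boxes $Q_{ij}$ of width $1/n$ and height $1/n^2$, where $j$ labels the rows, and put $d_{ij}=\diam h(Q_{ij})$. By quasisymmetry and invariance of domain, $h(Q_{ij})$ contains a $\rho$-ball of radius $c\,d_{ij}$. Comparing areas, we get $\sum d_{ij}^3\le C\lambda^3$. For $v$ in row $j$ let $l_n(v)=\sum_i d_{ij}$. H\"older's inequality gives
\[
 \int_{-1}^1 l_n(v)^3\,dv\le n^{-2}(2n)^2\sum_{i,j}d_{ij}^3\le 4C\lambda^3 .
\]
By Fatou's lemma, $\liminf l_n(v)<\infty$ for almost every $v$. The second coordinate of $h$ oscillates on $[-1,1]\times\{v\}$ by at most $\sum_i d_{ij}^2\le l_n(v)\max d_{ij}$, and $\max d_{ij}\to0$. So this coordinate is independent of $u$ for almost every $v$, and by continuity for every $v$. Thus $h=(F(u,v),G(v))$, and $F$ is strictly monotone in $u$.

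Let $|u|,|v|\le\frac12$, let $0<r\le r_0$, where $r_0\le\frac14$ and $\eta(2r_0)<1$, and let $v'=v+r^2$. Put
\[
 D(u)=|F(u+r,v)-F(u,v)|,\qquad \Delta=|G(v')-G(v)|^{1/2}.
\]
Quasisymmetry gives $\Delta\le\rho(h(u,v),h(u,v'))\le\eta(1)D(u)$. By the choice of $r_0$, the number $F(u,v)$ lies between $F(-1,v')$ and $F(1,v')$. Hence it equals $F(u',v')$ for some $u'$. The points $(u,v)$ and $(u',v')$ are at distance at least $r$, and their images are at distance $\Delta$. Therefore $D(u)\le\eta(1)\Delta$.

So $D(u)\approx\Delta$ for all $u$. Adding over consecutive intervals of length $r$ and using monotonicity, we get $\Delta/r\approx\lambda$. This gives the three estimates at distances at most $r_0$. They extend to larger distances by monotonicity and the triangle inequality.
\end{proof}

\begin{lem}\label{lem-form}
Let $\Om,\Om'$ be elliptic and let $h:\Sigma\to\Sigma'$ be a quasisymmetric homeomorphism. Then $h(\Ch)=\Ch'$. Moreover, there is $L$ such that every box of a fixed small size in an adapted chart of $S$ is mapped into an adapted chart of $S'$, in which, after a choice of signs, $h=(F(u,v),G(v))$ and
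\begin{equation}\label{eq-FG}
 \frac1L\le\frac{F(u,v)-F(u',v)}{u-u'}\le L,\qquad \frac1L\le\frac{G(v)-G(v')}{v-v'}\le L,\qquad |F(u,v)-F(u,v')|\le L|v-v'|^{1/2}.
\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq-geom} and Lemma~\ref{lem-rigid}, $h$ maps leaves into leaves outside the finite set $\Ch\cup h^{-1}(\Ch')$. Suppose that $p\in\Ch$ and $h(p)\notin\Ch'$. A small punctured neighborhood of $p$ in $\Sigma$ is a union of leaves converging to $p$. In an adapted chart at $h(p)$ all of them are mapped into the single line $v={\rm const}$ through $h(p)$, which is impossible. The same argument applies to $h^{-1}$. Hence $h(\Ch)=\Ch'$.

For $q$ near $p\in\Ch$ we have $\delta(q)\approx d(q,p)$ and $\delta'(h(q))\approx d(h(q),h(p))$. Quasisymmetry therefore gives
\[
 \frac{d(h(q),h(q'))}{\delta'(h(q))}\le C\eta\Big(C\,\frac{d(q,q')}{\delta(q)}\Big),
\]
and similarly for $h^{-1}$. Thus $h$ and $h^{-1}$ are uniformly continuous for the complete metrics of $S$ and $S'$. A box of a fixed small size is then mapped into a chart, and its image has $\rho$-diameter $\lambda\approx1$. Lemma~\ref{lem-rigid} applies with uniform constants.
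\end{proof}

We refer to a box and a target chart as in Lemma~\ref{lem-form} as \emph{matched charts}.

\section{Contact approximations of a boundary map}\label{sec-approx}

Throughout this section $\Om,\Om'$ are elliptic domains and $h:\Sigma\to\Sigma'$ is a quasisymmetric homeomorphism. Constants may depend on these data. We smooth $h$, connect the prolongations of the smoothed maps by contact flows, and extend the first prolongation to a full neighborhood of each characteristic point.

\subsection{Smoothing}

To a derivative $D=\bd_u^i\bd_v^j\bd_\eps^l$ we assign the weight $|D|=i+2j+l$.

\begin{lem}\label{lem-smooth}
For small $\eps>0$ there are diffeomorphisms $k_\eps:S\to S'$, depending smoothly on $\eps$, such that in all matched charts $k_\eps=(F_\eps,G_\eps)$ satisfies:
\begin{itemize}
\item[(a)] $|F_\eps-F|\le C\eps$ and $|G_\eps-G|\le C\eps^2$;
\item[(b)] $\bd_uF_\eps\ge c$, \ $\bd_vG_\eps\ge c$ and $|\bd_uG_\eps|\le C\eps^2$;
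\item[(c)] $|DF_\eps|\le C_D\,\eps^{1-|D|}$ and $|DG_\eps|\le C_D\,\eps^{2-|D|}$ whenever $|D|\ge1$.
\end{itemize}
\end{lem}

\begin{proof}
In one pair of matched charts, convolve $F$ and $G$ with a nonnegative mollifier of width $\eps$ in $u$ and $\eps^2$ in $v$. Then (a) and (b) follow from \eqref{eq-FG}, with $\bd_uG_\eps=0$. For (c), apply $D$ to the kernel. The result has integral zero and $L^1$-norm $O(\eps^{-|D|})$, while $F$ and $G$ oscillate on its support by $O(\eps)$ and $O(\eps^2)$, respectively.

For small $\eps$, conditions (a)--(c) survive a change of matched charts, with new constants. Indeed, under a change $(U(u,v),V(v))$ in the source, $\bd_u$ becomes a multiple of $\bd_u$, and $\bd_v$ becomes a combination of $\bd_u$ and $\bd_v$. So weights do not increase. Under a change in the target the new components are $U(F_\eps,G_\eps)$ and $V(G_\eps)$, and the chain rule gives (a) and (c). In both cases the two lower bounds in (b) acquire an error which is a bounded multiple of $\bd_uG_\eps=O(\eps^2)$.

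The conditions also survive patching. Let $k^1,k^2$ satisfy them, and let $\chi(u,v)\in[0,1]$ have bounded derivatives. Form $\chi k^1+(1-\chi)k^2$ in a target chart. Derivatives of $\chi$ multiply the differences $F^1_\eps-F^2_\eps=O(\eps)$ and $G^1_\eps-G^2_\eps=O(\eps^2)$ or their derivatives. This gives (a)--(c) again.

Now cover $S$ by boxes $Q_1,Q_2,\dots$ of a fixed size with bounded overlap. Take cutoffs $\chi_i$ supported in $Q_i$, with uniformly bounded derivatives, such that the interiors of the sets $\{\chi_i=1\}$ cover $S$. Let $k^{[i]}_\eps$ be the convolution on $Q_i$. Starting from $h$, replace at the $i$-th step the current map $k$ by $\chi_ik^{[i]}_\eps+(1-\chi_i)k$, computed in the $i$-th target chart. Each point is affected boundedly many times, and (a) holds at every step, so this is well defined. Near any point the final map $k_\eps$ arises from some $k^{[i]}_\eps$ by boundedly many patchings with other convolutions. Hence it satisfies (a)--(c).

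The Jacobian of $k_\eps$ in matched charts is at least $c^2-C\eps>0$. By (a), $k_\eps$ is proper and properly homotopic to $h$. So it is a covering with one sheet.
\end{proof}

\subsection{Passing from one scale to the next}

\begin{lem}\label{lem-steps}
There are $B\ge1$, decreasing sequences $\eps_j,r_j,R_j\to0$, $j\ge0$, and contactomorphisms $\Psi_j$ of $\Hei\setminus\Ch'$ with the following properties, where $K_j$ is the prolongation of $k_{\eps_j}$:
\begin{itemize}
\item[(1)] $\Psi_j$ is the identity outside $N'(r_j)$, and $K_j^{-1}(N'(r_j))\subset N(R_j)$;
\item[(2)] $\Psi_j\circ K_j=K_{j+1}$ on $N(R_{j+1})$;
\item[(3)] $\Psi_j$ and $K_j|_{N(R_j)}$ have stretch at most $B$.
\end{itemize}
\end{lem}

\begin{proof}
Let $K^\eps$ be the prolongation of $k_\eps$. In matched charts it maps the slope $m$ to $m'$, where
\[
 m'=\frac{\bd_uG_\eps+m\,\bd_vG_\eps}{\bd_uF_\eps+m\,\bd_vF_\eps},\qquad
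 m=\frac{m'\,\bd_uF_\eps-\bd_uG_\eps}{\bd_vG_\eps-m'\,\bd_vF_\eps}.
\]
Since $|\bd_vF_\eps|\le C/\eps$, there is $c_1>0$ such that the first denominator is at least $c/2$ on $N(c_1\eps)$ and the second one is at least $c/2$ on $N'(c_1\eps)$. Hence, for some $A\ge1$ and all $0<r\le c_1\eps$,
\begin{equation}\label{eq-height}
 K^\eps(N(r))\subset N'(Ar+A\eps^2),\qquad (K^\eps)^{-1}(N'(r))\subset N(Ar+A\eps^2).
\end{equation}
Put
\[
 \Lambda=9A^2,\qquad \eps_j=\Lambda^{-j}\eps_0,\qquad r_j=c_1\eps_{j+1},\qquad R_j=2Ar_j .
\]
We choose $\eps_0$ so small that all collars involved lie in $\Hei$ and that $A\eps_j^2\le r_j/4$ for all $j$. Note that $R_j\le c_1\eps_j$ and $R_{j+1}<r_j/(4A)$. The inclusion in (1) follows from \eqref{eq-height}.

The prolongations $K^\eps$ are generated by the time-dependent contact field $V_\eps=(\bd_\eps K^\eps)\circ(K^\eps)^{-1}$. In a target chart its Hamiltonian is
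\[
 (\bd_\eps G_\eps)\circ k_\eps^{-1}-m'\,(\bd_\eps F_\eps)\circ k_\eps^{-1}.
\]
Multiply this Hamiltonian by $\beta(\vartheta'/r_j)$, where $\beta$ is smooth, supported in $(-1,1)$ and equal to $1$ on $[-\frac12,\frac12]$. The resulting contact field does not depend on the chart, see Section~\ref{app-fields}. Let $\Psi_j$ be its flow from time $\eps_j$ to time $\eps_{j+1}$, extended by the identity outside $N'(r_j)$.

To see that the flow exists and to prove (3), we rescale. Around a point $(u_0,v_0)$ of $S$ use the coordinates
\[
 \big((u-u_0)/\eps_j,\ (v-v_0)/\eps_j^2,\ m/\eps_j\big),
\]
do the same around $h(u_0,v_0)$, and use the time $\eps/\eps_j\in[1/\Lambda,1]$. The contact structure keeps its form, and $du^2+dm^2$ is multiplied by the same factor in the source and in the target. By Lemma~\ref{lem-smooth}, the rescaled maps $k_\eps$ have Jacobians bounded below and bounded derivatives of every positive order, also in time. The bounds do not depend on $j$ or on the point.

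It follows that on $N(c_1\eps_j)$ the rescaled $K_j$ has bounded differential and Jacobian bounded below. By \eqref{eq-geom}, it has bounded stretch there. Since $r_j/\eps_j$ is a constant, the rescaled truncated Hamiltonian is also bounded together with all its derivatives. So the flow exists, it moves points by a bounded rescaled distance, and Gr\"onwall's inequality bounds the differentials of $\Psi_j$ and $\Psi_j^{-1}$. This proves (3).

Finally, let $q\in N(R_{j+1})$ and $\eps_{j+1}\le\eps\le\eps_j$. By \eqref{eq-height} we have $K^\eps(q)\in N'(r_j/2)$, where the truncated field equals $V_\eps$. So $\eps\mapsto K^\eps(q)$ is a trajectory of the truncated field, and (2) follows.
\end{proof}

\subsection{Extension near the characteristic points}

The collars $N(r)$ are pinched at the points of $\Ch$. We now fill in the missing cones. This is the step for which ellipticity is needed.

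\begin{lem}\label{lem-ends}
There are $r\in(0,R_0)$, an open set $U\supset\Sigma\cup N(r)$ and a contact embedding $\Phi_0:U\setminus\Ch\to\Hei\setminus\Ch'$ of bounded stretch such that $\Phi_0=K_0$ on $N(r)$.
\end{lem}

\begin{proof}
Fix $p\in\Ch$ and use normal coordinates at $p$ and at $h(p)$. Then both ends are parts of the cylinder $Z$. The map $k=k_{\eps_0}$ and its inverse have bounded derivatives of every positive order. By \eqref{eq-height}, the lines $dk(\ell)$ have bounded slopes. In Steps 1 and 2 we consider only sufficiently negative $s$.

\emph{Step 1: a path from the identity to $k$.} Let $\sigma$ be the first component of $k$. Along the leaves, parametrized by $s$, we have $c\le d\sigma/ds\le C$. Let $\gamma(s)$ be the restriction of $\sigma$ to one leaf. The circles $s={\rm const}$ have bounded length, so $\sigma-\gamma(s)$ is bounded. Therefore $w=\gamma^{-1}\circ\sigma-s$ is bounded together with all its derivatives.

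For $0\le\lambda\le1$ let $J_\lambda$ move each point along its leaf so that $s$ increases by $\lambda w$. Along the leaves, the derivative of $J_\lambda$ lies between two positive constants. Across them, $J_\lambda$ acts by the holonomy over an $s$-interval of bounded length. Hence $J_\lambda$ is a diffeomorphism onto a neighborhood of $s=-\infty$, and $J_\lambda^{\pm1}$ have bounded derivatives. By construction,
\[
 k\circ J_1^{-1}(s,\tau)=(\gamma(s),T(s,\tau)),\qquad |\bd_\tau T|\ge c .
\]
The isometry $(z,t)\mapsto(\bar z,-t)$ changes the signs of $\tau$ and $\mu$. Applying it to the normal coordinates at $h(p)$ if necessary, we may assume that $\bd_\tau T>0$. Then $T=\tau+e(s,\tau)$ for a real function $e$ on the end. We join the identity to $k$ by following first the path
\[
 (s,\tau)\mapsto\big(s+\lambda(\gamma(s)-s),\ \tau+\lambda e(s,\tau)\big)
\]
and then the path $k\circ J_{1-\lambda}^{-1}$. Denote the resulting piecewise smooth path by $\kappa_\lambda$, $0\le\lambda\le1$.

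The maps $\kappa_\lambda^{\pm1}$, and the velocity field
\[
 a\,\bd_s+b\,\bd_\tau=(\bd_\lambda\kappa_\lambda)\circ\kappa_\lambda^{-1},
\]
have bounded derivatives of every positive order in $(s,\tau)$. The functions $a$ and $b$ themselves may be unbounded. The first component of $\kappa_\lambda$ tends to $-\infty$ with $s$, uniformly in $\lambda$. Moreover, the lines $d\kappa_\lambda(\ell)$ have bounded slopes: on the first path the differentials are triangular, and on the second one $J_\lambda$ preserves $\ell$. Hence there are $r>0$ and $\mu_0$ such that $d\kappa_\lambda$ maps all lines of $N(r)$ to lines with $|\mu|<\mu_0$.

\emph{Step 2: a contact flow on $\Hei\setminus\{0\}$.} With respect to $\omega$, the prolongations of $\kappa_\lambda$ are generated by the Hamiltonian $|z|^2(b-\mu a)$. Let $\bar a(s),\bar b(s)$ be the means of $a,b$ over the circles, and write $n=\log\|(z,t)\|$. Take a compactly supported smooth function $\beta(\mu)$ equal to $1$ for $|\mu|\le\mu_0$, and put
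\[
 H=2t\,\bar a(n)+|z|^2\,\bar b(n)+\beta(\mu)\,|z|^2\Big(b-\bar b(n)-\mu\big(a-\bar a(n)\big)\Big).
\]
This function is smooth in a punctured neighborhood of $0$, including the $t$-axis. Since $2t=-\mu|z|^2$, it equals $|z|^2(b-\mu a)$ where $|\mu|\le\mu_0$. We have $n-s=\frac14\log(1+\mu^2/4)$. So on the support of $\beta$ the expression in the large parentheses is bounded together with all its derivatives in $(s,\tau,\mu)$. We multiply $H$ by a cutoff equal to $1$ near $0$, so that it becomes defined on $\Hei\setminus\{0\}$.

The Hamiltonians $2t$ and $|z|^2$ generate dilations and rotations, which preserve $\tilde g=g/\|\cdot\|^2$. Near a point with $n=n_0$, subtract from $H$ the constant combination $2t\,\bar a(n_0)+|z|^2\bar b(n_0)$. Dilate the point to the unit sphere and divide the remainder by $e^{2n_0}$. The resulting function has bounded derivatives of order at most two at the point, uniformly in $n_0$, because $\bar a$ and $\bar b$ have bounded derivatives. Hence the Lie derivative of $\tilde g$ along the contact field of $H$ is bounded on horizontal vectors. Along the trajectories we also have $|dn/d\lambda|\le C(1+|n|)$. So the flow exists for $0\le\lambda\le1$, and its time-one map $E_p$ is a contactomorphism of $\Hei\setminus\{0\}$ with bounded stretch near $0$. It tends to $0$ at $0$.

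For $q\in N(r)$ close to $p$, the prolongations of $\kappa_\lambda$ move $q$ inside the region where $H=|z|^2(b-\mu a)$. Therefore $E_p(q)=K_0(q)$.

\emph{Step 3: gluing.} Take the same $r$ for all $p\in\Ch$, and choose balls $B_p$ centered at $p$ such that $E_p=K_0$ on $N(r)\cap B_p$. Let $U$ be the union of $N(r)$ and of much smaller concentric balls. Define $\Phi_0=K_0$ on $N(r)$ and $\Phi_0=E_p$ on the smaller punctured balls. This map is injective. Indeed, suppose that $E_p(q)=K_0(q')$ with $q$ in a smaller ball and $q'\in N(r)$. Then $K_0(q')$ is close to $h(p)$, so $q'\in B_p$. Hence $E_p(q)=E_p(q')$ and $q=q'$. Distinct smaller balls have disjoint images.
\end{proof}

\section{Extension of quasiconformal mappings in $\Hei$}\label{sec-ext}

We now assemble the approximations of Section~\ref{sec-approx} into an extension of the boundary map to a two-sided neighborhood. From this we derive:
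\begin{itemize}
\item the Beurling--Ahlfors theorem for elliptic domains bounded by spheres (Theorem~\ref{thm-ba}),
\item a substitute for the reflection principle (Theorem~\ref{thm-refl}),
\item both results for the vertical half-space (Theorem~\ref{thm-half}).
\end{itemize}

\begin{thm}\label{thm-collar}
Let $\Om,\Om'\subset\Hei$ be elliptic domains. Every quasisymmetric homeomorphism $h:\bd\Om\to\bd\Om'$ extends to a quasiconformal homeomorphism $\Phi$ between neighborhoods of $\bd\Om$ and $\bd\Om'$, which is a smooth contactomorphism off $\bd\Om$.
\end{thm}

\begin{proof}
Let $\Phi_0$, $U$ and $r$ be as in Lemma~\ref{lem-ends}, and put $\Phi_{j+1}=\Psi_j\circ\Phi_j$. By Lemma~\ref{lem-steps}(2) and induction, $\Phi_j=K_j$ on $N(\min\{r,R_j\})$. Choose $j_0$ with $R_{j_0}\le r$, and let $j\ge j_0$. Since $\Phi_j$ is injective, Lemma~\ref{lem-steps}(1) shows that $N'(r_j)$ lies in the image of $\Phi_j$ and that $\Phi_j^{-1}(N'(r_j))\subset N(R_j)$. Hence
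\begin{equation}\label{eq-layers}
 \Phi_{j+1}=\Phi_j\ \text{ outside }N(R_j),\qquad \Phi_{j+1}=\Psi_j\circ K_j\ \text{ on }N(R_j),
\end{equation}
and all $\Phi_j$ with $j\ge j_0$ have the same image $U'$.

By \eqref{eq-layers}, the differential of $\Phi_j$ at any point is that of $\Phi_{j_0}$ or that of a single map $\Psi_i\circ K_i$ at a point of $N(R_i)$. So the stretch does not accumulate: all $\Phi_j$ have stretch at most a fixed $B_1$. Therefore $\Phi_j$ and $\Phi_j^{-1}$ are locally $B_1$-Lipschitz, on neighborhoods independent of $j$, for the length distances of $g/\delta^2$ and $g/\delta'^2$.

Off $S$ the sequence $\Phi_j$ is locally eventually constant. On $S$ we have $\Phi_j=K_j\to h$, by Lemma~\ref{lem-smooth}(a) and \eqref{eq-height}. In the same way, $\Phi_j^{-1}$ is eventually constant off $S'$ and converges to $h^{-1}$ on $S'$. Thus $\Phi_j$ converges to a locally $B_1$-bi-Lipschitz homeomorphism $\Phi:U\setminus\Ch\to U'$, which equals $h$ on $S$ and is a contactomorphism off $S$. Since $\delta$ and $\delta'$ are continuous, $H_\Phi$ is bounded on $U\setminus\Ch$.

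For $p\in\Ch$ put $\Phi(p)=h(p)$. Every small sphere centered at $p$ meets $S$, and any two of its points can be joined in $U\setminus\Ch$ by a horizontal curve of bounded $g/\delta^2$-length. The function $\log\delta'$ is Lipschitz for the length distance of $g/\delta'^2$. Hence $d(\Phi(q),h(p))$ varies only by a bounded factor as $q$ runs over the sphere, and it tends to $0$ with the radius. So $\Phi$ is continuous at $p$ and $H_\Phi(p)<\infty$. As $\Phi$ is a continuous injection of $U$, its image is open.
\end{proof}

We orient $\bd\Om$ and $\bd\Om'$ as boundaries. The map $\Phi$ is sense-preserving. Therefore, if $h$ is sense-preserving, then $\Phi$ takes the inner side of $\bd\Om$ to the inner side of $\bd\Om'$, and the outer side to the outer side.

\medskip
{\bf The Beurling--Ahlfors theorem}
\medskip

\begin{thm}[The Beurling--Ahlfors theorem in $\Hei$]\label{thm-ba}
Let $\Om,\Om'\subset\Hei$ be elliptic domains whose boundaries are topological spheres, for instance smooth bounded convex domains. For a homeomorphism $h:\bd\Om\to\bd\Om'$ the following are equivalent:
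\begin{itemize}
\item[(1)] $h$ is the boundary map of a quasiconformal mapping of $\Om$ onto $\Om'$;
\item[(2)] $h$ is quasisymmetric and sense-preserving;
\item[(3)] $h$ extends to a quasiconformal homeomorphism of $\Hei$ which maps $\Om$ onto $\Om'$.
\end{itemize}
\end{thm}

\begin{proof}
Clearly (3) implies (1). Theorem~\ref{thm-qs} shows that (1) implies (2), since quasiconformal mappings are sense-preserving.

Assume (2) and let $\Phi$ be given by Theorem~\ref{thm-collar}. Restrict $\Phi$ to a closed tubular neighborhood $P$ of $\bd\Om$, bounded by two smooth spheres. Their images are smooth spheres as well. By Alexander's theorem, the complement of the interior of $P$ in $S^3=\Hei\cup\{\infty\}$ consists of two smooth closed balls $D_-\subset\Om$ and $D_+\ni\infty$. Likewise $\Phi(P)$ determines balls $D'_-\subset\Om'$ and $D'_+\ni\infty$, and $\Phi(\bd D_\pm)=\bd D'_\pm$.

By Corollary~\ref{cor-ball} there are contactomorphisms $D_\pm\to D'_\pm$ equal to $\Phi$ on $\bd D_\pm$. After composing with a contactomorphism supported in the interior of $D'_+$, we may assume that $\infty$ is fixed, see Section~\ref{app-fields}. Together with $\Phi|_P$ these maps form a homeomorphism of $\Hei$ which extends $h$ and takes $\Om$ to $\Om'$.

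By compactness, the two new pieces are quasiconformal in the interiors of $D_\pm$. Near $\bd D_\pm$ they are bi-Lipschitz for the inner length distances. These are locally comparable to $d$, because smooth bounded domains are uniform. Observation~\ref{obs-glue} now gives (3).
\end{proof}

In particular, two such domains are quasiconformally equivalent exactly when their oriented boundaries are quasisymmetrically equivalent.

\medskip
{\bf A substitute for the reflection principle}
\medskip

\begin{thm}\label{thm-refl}
Let $f:\Om\to\Om'$ be a quasiconformal mapping between elliptic domains in $\Hei$. Then $f$ extends to a quasiconformal mapping of a neighborhood of $\overline\Om$. If $\bd\Om$ is a topological sphere, then $f$ extends to a quasiconformal homeomorphism of $\Hei$.
\end{thm}

\begin{proof}
By Theorem~\ref{thm-qs}, $f$ is quasisymmetric on $\overline\Om$, and its boundary map $h$ is sense-preserving. Let $\Phi$ be the extension of $h$ given by Theorem~\ref{thm-collar}, restricted to a tubular neighborhood of $\bd\Om$. If $\bd\Om$ is a sphere, take the global extension from Theorem~\ref{thm-ba} instead. The map equal to $f$ on $\overline\Om$ and to $\Phi$ outside $\Om$ is an embedding. It is quasiconformal by Observation~\ref{obs-glue}.
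\end{proof}

\medskip
{\bf The half-space}
\medskip

\begin{thm}\label{thm-half}
Every quasisymmetric homeomorphism of the vertical plane $W$ extends to a bi-Lipschitz homeomorphism of $\Hei$. The quasiconformal self-maps of $\Hei^+$ which take bounded sets to bounded sets have as boundary maps exactly the sense-preserving quasisymmetric homeomorphisms of $W$. Each of these self-maps extends to a quasiconformal homeomorphism of $\Hei$.
\end{thm}

\begin{proof}
We use the coordinates \eqref{eq-flat}, with $\vartheta=m$ and $\delta=1$. Apply Lemma~\ref{lem-rigid}, after dilations, to larger and larger boxes. The constants depend only on $\eta$, so the dilation factors of $h$ on all these boxes are comparable. The isometries $(x,y,t)\mapsto(-x,-y,t)$ and $(x,y,t)\mapsto(x,-y,-t)$ reverse $u$ and $v$ on $W$, respectively. After composing with them, we may assume that \eqref{eq-FG} holds on all of $W$.

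Define $k_\eps$ by convolution for every $\eps>0$. Then $\bd_uG_\eps=0$, and the terms $A\eps^2$ in \eqref{eq-height} are absent. So Lemma~\ref{lem-steps} holds for all $j\in\mathbb Z$, with $\eps_j=\Lambda^{-j}$. Put $\Phi=h$ on $W$ and
\[
 \Phi=\Psi_j\circ K_j\quad\text{on }N(R_j)\setminus N(R_{j+1}),\qquad j\in\mathbb Z .
\]
For any $i$, the proof of Theorem~\ref{thm-collar} can be started from $K_i$ on $N(R_i)$, and by \eqref{eq-layers} it produces $\Phi|_{N(R_i)}$. Hence $\Phi$ is a locally bi-Lipschitz embedding of $N(R_i)$, with a constant independent of $i$, and its image contains $N'(r_i)$. Letting $i\to-\infty$, we see that $\Phi$ is a homeomorphism of $\Hei$ which is uniformly locally bi-Lipschitz. As $d$ is comparable to a length distance, $\Phi$ is bi-Lipschitz.

The map $\Phi$ preserves $\Hei^+$ when $h$ is sense-preserving. The remaining claims follow from Theorem~\ref{thm-qs} and Observation~\ref{obs-glue}, as above.
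\end{proof}

\begin{ex}\label{ex-rough}
Let $G$ be an increasing bi-Lipschitz map of $\R$, and let $w$ be any H\"older continuous function with exponent $1/2$, possibly nowhere differentiable. Then $(x,0,t)\mapsto(x+w(t),0,G(t))$ is the boundary map of a quasiconformal self-map of $\Hei^+$. On the other hand, \eqref{eq-FG} shows that all boundary maps in Theorems~\ref{thm-ba} and~\ref{thm-half} preserve sets of zero area. So the singular boundary maps of \cite{ba} have no counterpart here.
\end{ex}

\begin{cor}\label{cor-local}
Let $f:\Om\to\Om'$ be a quasiconformal mapping between arbitrary smooth bounded domains in $\Hei$. If $p\in\bd\Om$ and $f(p)$ are noncharacteristic, then $f$ extends quasiconformally to a neighborhood of $p$. Such points form an open dense subset of $\bd\Om$.
\end{cor}

\begin{proof}
The construction of Section~\ref{sec-collar} is local at noncharacteristic points. It gives contact coordinates $(u,v,m)$ near $p$ and near $f(p)$ in which the boundaries are $\{m=0\}$. By Theorem~\ref{thm-qs} and Lemma~\ref{lem-rigid}, the boundary map satisfies \eqref{eq-FG} on a box $[-a,a]^2$ centered at $p$. Let $\hat u,\hat v$ be the points of $[-a,a]$ nearest to $u,v$. The map
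\[
 (u,v)\mapsto\big(F(\hat u,\hat v)+u-\hat u,\ G(\hat v)+v-\hat v\big)
\]
satisfies \eqref{eq-FG} on the whole plane. Extend it by Theorem~\ref{thm-half}, and glue the extension to $f$ near $p$ by Observation~\ref{obs-glue}. The two maps fit together injectively, since both are sense-preserving. Finally, the characteristic set is closed, and it has empty interior because $\ker\omega$ has no integral surfaces.
\end{proof}

\appendix
\section{Appendix}

Here we state the results from contact geometry used above. A general reference is Geiges~\cite{gei}.

\subsection{Contact vector fields}\label{app-fields}

A vector field is \emph{contact} if its flow preserves the contact structure $\ker\alpha$. The map $V\mapsto H=\alpha(V)$ is a bijection between contact fields and smooth functions, and $H$ is called the \emph{Hamiltonian} of $V$. For $\alpha=dv-m\,du$ the field with Hamiltonian $H$ is
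\[
 V=-H_m\,\bd_u+(H-mH_m)\,\bd_v+(H_u+mH_v)\,\bd_m .
\]
The prolongation of the flow of $a\,\bd_u+b\,\bd_v$ has Hamiltonian $b-ma$.

If $\alpha$ is multiplied by a nonvanishing function, then all Hamiltonians are multiplied by the same function. Hence multiplying the Hamiltonian by a cutoff is an operation on contact fields which does not depend on $\alpha$. The formula for $V$ also shows that compactly supported contact fields take every value at a given point. So their flows generate a group which acts transitively on any connected contact manifold.

\subsection{Contact structures on the ball}

The standard contact structure on $S^3$ is tight, by a theorem of Bennequin~\cite{be}, and restrictions of a tight structure are tight.

\begin{thm}[Eliashberg~{\cite[Theorem 2.1.3]{el}}]\label{thm-el}
Two tight contact structures on the closed $3$-ball which coincide near the boundary are isotopic by an isotopy fixing the boundary pointwise.
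\end{thm}

\begin{cor}\label{cor-ball}
Let $D,D'\subset S^3$ be smooth closed balls. Let $\Phi$ be a contactomorphism between neighborhoods of $\bd D$ and $\bd D'$ which takes $\bd D$ to $\bd D'$ and the inner side to the inner side. Then there is a contactomorphism $D\to D'$ equal to $\Phi$ on $\bd D$.
\end{cor}

\begin{proof}
By Smale's theorem~\cite{sm} and the uniqueness of smooth collars, there is a diffeomorphism $D\to D'$ equal to $\Phi$ near $\bd D$. The pullback of the standard structure under this map is tight, and it agrees with the standard structure near $\bd D$. Precompose the diffeomorphism with the final map of the isotopy from Theorem~\ref{thm-el} which takes the standard structure to this pullback.
\end{proof}

\end{document}
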